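\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{question}{Question}

\begin{document}

\title[Coefficient fields at fixed level]{On coefficient fields of newforms\\ of fixed level and large weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

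\begin{abstract}
Let $N$ be any level exactly divisible by $8$, and let $k_0\ge 18$ be even. We show that when $k\equiv k_0 \pmod{2^r}$, the prime $2$ has ramification index at least a constant times $2^r$ in the coefficient field of all but an arbitrarily small proportion of the newforms of level $N$ and weight $k$.

Hence the newforms of bounded degree have density zero as the weight tends $2$-adically to $k_0$. In the weights $k_0+2^r$ most coefficient fields have degree $\gg k$, the order of magnitude predicted by the generalized Maeda conjecture.

The proof compares the periods of a form on supersingular discs with rank one connections on the elliptic curve $y^2=1+4X^3$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is an odd positive integer and $N=8M$. We fix embeddings of $\overline{\Q}$ into $\C$ and $\C_2$. The valuation $v$ of $\C_2$ satisfies $v(2)=1$, and $|\cdot|=2^{-v}$. For even $k$, let $\cF_k$ be the set of normalized newforms in $S_k(\Gamma_0(N))$. Its cardinality is asymptotic to a positive multiple of $k$. For $f\in\cF_k$ we write $K_f$ for the coefficient field and $e(f)$ for the ramification index of its closure in $\C_2$. Thus $e(f)\le[K_f:\Q]$.

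Maeda's conjecture \cite{hm} implies that in level one the newforms of a given weight are all Galois conjugate. For a general fixed level, Tsaknias \cite{tsaknias} conjectured that the number of Galois orbits is bounded independently of the weight; see also \cite{dpt} and \cite{roberts}. This would give positive answers to both parts of the following question.

\begin{question}
Fix the level and let the weight $k$ grow. Do the newforms with $[K_f:\Q]\le d$ have density zero for every $d$? Is $[K_f:\Q]\gg k$ for most $f$?
\end{question}

When the weight is fixed and the level grows, density zero was proved by Serre \cite{serre} for levels prime to a given prime and by Binder \cite{binder} in general. Shin and Templier \cite{st} treat classical groups, and \cite{bpr} gives lower bounds for the largest degree. These arguments use that there are only finitely many Weil numbers of given weight and bounded degree, and this is of no help when the weight grows. At fixed level, Dieulefait, Pacetti and Tsaknias \cite{dpt} bound the number of orbits from below. We know of no published result that answers either part of the question for some level along some infinite sequence of weights.

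We answer both parts, for every level exactly divisible by $8$, along weights that converge $2$-adically.

\begin{thm}\label{thm:main}
Let $k_0\ge18$ be even and let $\varepsilon>0$. There is $c=c(N,k_0,\varepsilon)>0$ such that
$$
\#\{f\in\cF_k : e(f)\le c\,2^r\}\le\varepsilon k
$$
for all $r\ge1$ and all $k>k_0$ with $k\equiv k_0\pmod{2^r}$.
\end{thm}

\begin{cor}\label{cor:main}
Let $k_0\ge 18$ be even.
\begin{enumerate}[(a)]
\item For every $d$, the proportion of $f\in\cF_k$ with $[K_f:\Q]\le d$ tends to $0$ as $k>k_0$ tends $2$-adically to $k_0$.
\item For every $\varepsilon>0$ there is $C$ such that, for all $k=k_0+2^r$ with $r\ge1$, all but $\varepsilon k$ elements of $\cF_k$ have $[K_f:\Q]\ge k/C$ and lie in a union of at most $C$ Galois orbits.
\end{enumerate}
\end{cor}

\begin{proof}
Both parts follow from Theorem~\ref{thm:main}, because the orbit of $f$ has $[K_f:\Q]\ge e(f)$ elements and $\#\cF_k\asymp k$.
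\end{proof}

We do not settle the question for arbitrary sequences of weights; see Section~\ref{sec:remarks}. Note also that Buzzard \cite{buzzard} asked whether local coefficient fields have bounded degree at primes not dividing the level. Our prime divides the level.

To prove the theorem we attach to each newform $f$ a point $\gamma_f$ of a projective line, by taking periods on supersingular discs. This is an explicit version of the idea of recovering the Hodge filtration from de Rham periods, due to Teitelbaum \cite{teitelbaum} in the Steinberg case and to Dospinescu and Le Bras \cite{dlb} in the supercuspidal case. The $\gamma_f$ are the zeros of a determinant. We compare different weights by dividing by a high power of a fixed form, as in Serre's theory of $p$-adic modular forms. The determinant then becomes a Fredholm determinant on a space of Fuchsian systems. In the limit these systems are induced from a supersingular elliptic curve. Division by $2$ on that curve ramifies, so forms with small $e(f)$ must cluster at torsion points. Potential theory shows that few forms can do so.

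Section~\ref{sec:forms} describes the forms and the discs, and Section~\ref{sec:periods} constructs $\gamma_f$. The Fuchsian systems appear in Section~\ref{sec:op} and their limits in Section~\ref{sec:limit}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:remarks} discusses the range of weights.

\section{Modular forms and supersingular discs}\label{sec:forms}

\subsection{The spaces of forms}

Let $\Gamma=\Gamma_0(2)\cap\Gamma_1(5M)$, and let $h$ be the degree of the Hodge bundle on the modular curve $X_\Gamma$. The Hasse invariant modulo $2$ has weight one and simple zeros, so $X_1(5M)$ has $h/3$ supersingular points in characteristic $2$.

Let $t=(\eta(\tau)/\eta(2\tau))^{24}$. Then $\sqrt t$ transforms under $\Gamma_0(2)$ by the character $\chi\mat ab{2c}d=(-1)^{b+c}$. Put $S_k=S_k(\Gamma,\chi)$. We regard its elements as $k/2$-differentials on the double cover of $X_\Gamma$ defined by $\sqrt t$.

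\begin{lem}\label{lem:space}
Let $k\ge4$ be even. Then $S_k$ is the space of sections of a line bundle on $X_\Gamma$ of degree less than $kh$ with vanishing $H^1$, and $\dim S_k=(k-1)h$. The map $f\mapsto f(\tau/2)$ identifies the $2$-new subspace of $S_k(\Gamma_0(8)\cap\Gamma_1(5M))$ with $S_k$.
\end{lem}

\begin{proof}
Let $c$ be the number of cusps of $X_\Gamma$. As $t$ has odd order at each of them, the bundle has degree $kh-c/2$. The canonical bundle has degree $2h-c$, so Riemann--Roch gives the first assertion.

If $f$ is $2$-new, then $U_2$ kills both $f$ and its Atkin--Lehner transform. Hence, in the local representation at $2$, the matrices $\mat1101$ and $\mat1021$ act by $-1$ on $f(\tau/2)$, while the diagonal units act trivially. These matrices topologically generate the Iwahori subgroup, so $f(\tau/2)\in S_k$. The curves for $\Gamma_0(2^i)\cap\Gamma_1(5M)$ with $i=3,2,1$ have Hodge degrees $4h,2h,h$ and $2c,3c/2,c$ cusps. If $d_i$ are the dimensions of their spaces of cusp forms, the $2$-new subspace has dimension $d_3-2d_2+d_1=(k-1)h$.
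\end{proof}

By newform theory and strong multiplicity one, $S_k=\bigoplus_\pi S_\pi$, where the $S_\pi$ are pairwise non-isomorphic simple modules for the algebra of all Hecke correspondences away from $2$. Distinct elements of $\cF_k$ belong to distinct summands.

\subsection{The discs}

Put $\rho=2^{1/25}$ and $\rho'=2^{1/30}$. Let $D$ be the disc $|X|\le\rho$, and let $|\cdot|_s$ denote the Gauss norm of radius $s$. Write $y^2=1+4X^3$. We let $K$ be a sufficiently large finite extension of the completed maximal unramified extension of $\Q_2$. It will not depend on $k$.

\begin{prop}\label{prop:discs}
There are embeddings $\iota_1,\dots,\iota_h:D\to X_\Gamma$ over $K$, with disjoint images and all lifting the same map to $X_0(2)$, such that the following hold.
\begin{enumerate}[(a)]
\item $\iota_i^*t$ is $y^2$ times the square of a unit.
\item Each branch of a Hecke correspondence away from $2$ carries $\iota_i$ to some $\iota_{i'}\circ\alpha$, where $\alpha$ is a M\"obius transformation with $|\alpha(X)-X|<1$ on $D$.
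\item There is a form $\varphi$ of weight $4$ on $\Gamma_0(2)$ whose zeros on $X_\Gamma$ consist of four points with $|X|<1$ in each disc, counted with multiplicity.
\end{enumerate}
\end{prop}

\begin{proof}
The curve $Y^2+axY+Y=x^3$, $|a|<1$, is the universal deformation of the supersingular elliptic curve in characteristic $2$. We use the following facts from \cite[\S23]{gh}. The period map restricts to an isomorphism from the disc $v(a)\ge1/2$ to a disc $v(z)\ge1/2$. The automorphism group of the formal group acts there by
$$
z\mapsto\frac{bz+2\bar c}{cz+\bar b},\qquad b\in W(\F_4)^\times,\ c\in W(\F_4).
$$
So on the circle $v(z)=1/2$ the residue discs fall into orbits of three. The stabilizer of a residue disc is given by $b\equiv1\pmod 2$, and it moves $z$ by at most $|2|$.

The points of order $2$ are $x=-w^{-2}$, where $a=w^2-2/w$. The circle $v(w)=1/2$ maps isomorphically onto $v(a)=1/2$. It singles out the point with the largest $|x|$, that is, the canonical subgroup, which is respected by isogenies of odd degree. The function $j=a^3(a^3-24)^3/(a^3-27)$ has poles of odd order. Therefore $t$ has odd order at each of the eight cusps $w=0$, $w=\infty$, $w^3=-1$, $w^3=8$, and up to a square it equals
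$$
u=(1+w^3)(1-8w^{-3}).
$$
On the residue disc $w=\sqrt{-2}\,(1+\epsilon)$, $|\epsilon|<1$, we have
$$
u=-7+(\sqrt{-2})^3\bigl((1+\epsilon)^3+(1+\epsilon)^{-3}\bigr)=-7+(\sqrt{-2})^3(2+9\epsilon^2-9\epsilon^3+\cdots).
$$
Let $\xi$ be an affine function of $z$ that identifies this disc with $|\xi|<1$. Whatever the centre, $u/u(0)=1+\sum u_i\xi^i$ with $v(u_i)\ge3/2$, and equality holds for $i=2,3$ but not for $i=1$. The series $(u'^2-2uu'')/8$ is integral and its reduction vanishes to order exactly $4$. It therefore has a zero, which we take as the centre. Then $u_1^2=4u_2$, and
$$
\frac{u}{u(0)(1+u_1\xi/2)^2}=1+u_3\xi^3+\sum_{i\ge4}\tilde u_i\xi^i,\qquad v(\tilde u_i)\ge3/2 .
$$
Define $X$ by $u_3\xi^3=4X^3$, so that $v(\xi)=v(X)+1/6$. On $D$ we have $v(\xi)>1/8$. The last sum is then smaller than $|4|$, which gives (a).

The three translates of $D$ at each of the $h/3$ supersingular points give the $\iota_i$. An isogeny of odd degree acts through an automorphism of the formal group, and the stabilizer moves $X$ by at most $2^{-1/3}$. This gives (b). For (c), let $t_0$ be the value of $t$ at $X=0$ and take $\varphi=(t-t_0)\eta(2\tau)^{16}/\eta(\tau)^8$. Its zeros above a supersingular point form the orbit of $X=0$ under the twelve automorphisms modulo $\pm1$ of the supersingular curve. Four of these stabilize $D$.
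\end{proof}

\section{Periods}\label{sec:periods}

Put $\nabla F=y\,(F/y)'$, and let $H$ be the quotient of $\OO(D)\,dX/y$ by the exact forms $\nabla F\,dX/y$.

\begin{lem}\label{lem:nabla}
Let $2^{1/48}<s\le\rho$. For the norm $|\cdot|_s$ on functions meromorphic on $|X|=s$, the operator $\nabla^{16}$ is a non-zero constant times multiplication by $X^{32}$, plus an operator of smaller norm. Consequently:
\begin{enumerate}[(a)]
\item $|\nabla F|_s\gg|F|_s$;
\item for $0\ne F\in\OO(D)$, the function $\nabla^{16}F$ has $32$ more zeros in $D$ than $F$;
\item $\dim H=2$, and each $\gamma\in H^\vee$ is continuous for $|\cdot|_s$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $y(X)/y(X+\delta)=\sum c_i\delta^i$. This series equals $\sum(-1)^i\binom{2i}{i}w^i$ with $w=(3X^2\delta+3X\delta^2+\delta^3)/y^2$. So $|c_i|_s\le s^{2i}/2$ for $i\ge1$. As $v\bigl(\binom{32}{16}\bigr)=1$, the coefficient $c_{16}$ is a unit times $2X^{32}$ plus smaller terms. In Leibniz's formula
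$$
\frac{\nabla^{16}F}{16!}=\sum_{i=0}^{16}c_i\frac{F^{(16-i)}}{(16-i)!}
$$
the last term dominates, since $s^{48}>2$. This proves the first assertion, (a) and (b). On each disc $|X|\le s$ the operator $\nabla^{16}$ is injective with closed image of codimension $32$. So $\nabla$ has closed image of codimension $2$. Polynomials are dense, so the cokernel does not depend on $s$.
\end{proof}

Let $V_k$ be the span of the $X^l(dX)^{1-k/2}$ for $0\le l\le k-2$. It is stable under M\"obius transformations. For $\gamma\in H^\vee$ define
$$
\Lambda_\gamma:S_k\to(V_k^\vee)^h,\qquad \Lambda_\gamma f=\bigl(\theta\mapsto\gamma(\theta\cdot\iota_i^*f)\bigr)_i .
$$
Both spaces have dimension $(k-1)h$. Put $\Pi_k(\gamma)=\det\Lambda_\gamma$.

\begin{prop}\label{prop:periods}
Let $k\ge18$ be even. Then $\Pi_k=\prod_\pi \ell_\pi^{\dim S_\pi}$ for non-zero linear forms $\ell_\pi$ on $H^\vee$. If $\pi$ belongs to $f\in\cF_k$, the zero $\gamma_f\in\PP(H^\vee)$ of $\ell_\pi$ is rational over $KK_f$.
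\end{prop}

\begin{proof}
Let $\alpha$ be as in Proposition~\ref{prop:discs}(b). The series $\sum c_i\delta^i$ converges for $|\delta|<\rho^{-2}$, and the proof of that proposition gives $|\alpha(X)-X|\le2^{-1/3}<\rho^{-2}$. For $\omega\in\OO(D)\,dX/y$ we can therefore integrate the Taylor series of $\omega$ from $X$ to $\alpha(X)$. The result lies in $\OO(D)/y$ and is a primitive of $\pm\alpha^*\omega-\omega$, where the sign depends only on the lift of $\alpha$ to the double cover. So $\alpha$ acts on $H$ by $\pm1$. It follows that for each correspondence $T$ away from $2$ there is an operator $T'$, independent of $\gamma$, with $\Lambda_\gamma T=T'\Lambda_\gamma$.

Suppose that $f\ne0$ is killed by all $\Lambda_\gamma$, and write $\iota_i^*f=F_i\,(dX)^{k/2}/y$. Repeated integration by parts gives $F_i\in\nabla^{k-1}\OO(D)$. Then $F_i$ has at least $32\lfloor(k-1)/16\rfloor\ge k$ zeros. So $f$ has at least $kh$ zeros, contradicting Lemma~\ref{lem:space}.

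Thus the restrictions $\Lambda_\gamma|_{S_\pi}$ span a space of dimension $d_\pi\ge1$. By Schur's lemma their images span $d_\pi$ copies of $S_\pi$, and the sum over $\pi$ is direct. Comparing dimensions gives $d_\pi=1$ for all $\pi$. So $\Lambda_\gamma|_{S_\pi}$ is a linear form $\ell_\pi(\gamma)$ times a fixed injection, and the factorization follows. Finally, $\gamma_f$ is the kernel of the map $\gamma\mapsto\Lambda_\gamma f$, which is defined over $KK_f$.
\end{proof}

\section{Orthogonal polynomials and Fuchsian systems}\label{sec:op}

From now on $k_0\ge18$ is fixed and $k=k_0+n$ with $4\mid n$. Implied constants never depend on $n$ or $\gamma$. We allow $\gamma$ to have values in any complete extension of $K$.

The matrix $Y$ below is that of Fokas, Its and Kitaev \cite{fik}, and its differential equation is classical; see \cite{magnus}. What we need is a $2$-adic bound that is uniform in $n$.

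\subsection{Uniform bounds}

Choose a root $e$ of $1+4X^3$, so that $|e|=2^{2/3}$, and put $\mu=(X-e)/y$. Let $[\,\cdot\,]_-$ denote the part of a Laurent series with negative exponents. For $\gamma\neq0$ and $F\in\OO(D)$ put
$$
\widehat F=\sum_{i\ge0}\gamma(FX^i\mu\,dX)\,X^{-i-1}=[F\,\widehat1\,]_- .
$$
This converges for $|X|>2^{1/48}$. If $F\ne0$ then $\widehat F\ne0$, since the largest ideal of $\OO(D)$ killed by $\gamma$ is stable under differentiation and is therefore zero.

Let $\tau_n(\gamma)=\det\bigl(\gamma(X^{i+l}\mu\,dX)\bigr)_{0\le i,l<n}$. If $\tau_n(\gamma)\ne0$, there are unique polynomials $P$, monic of degree $n$, and $P^*$, of degree less than $n$, such that
$$
Y=\begin{pmatrix}X^{-n}P&X^n\widehat P\\X^{-n}P^*&X^n\widehat{P^*}\end{pmatrix}=I+O(1/X).
$$
The determinant of $Y$ is a polynomial, hence equal to $1$. Let $p_1$ be the coefficient of $X^{-1}$ in $Y_{11}$.

\begin{lem}\label{lem:bounds}
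\begin{enumerate}[(a)]
\item For each $n>0$ and $\gamma\ne0$ there is a choice of $e$ for which $\tau_n(\gamma)\ne0$ and $|p_1|\le2$.
\item If $\tau_n(\gamma)\neq0$ and $|p_1|\le R$, then a diagonal conjugate of $Y$ is bounded on $|X|\ge\rho'$ by a constant depending only on $R$.
\end{enumerate}
\end{lem}

\begin{proof}
As $\gamma$ kills the forms $d(y^2\mu X^i)$, the series $y^2\mu\,(\widehat1/\mu)'$ is a polynomial. Hence for any polynomial $F\neq0$ the Wronskian
$$
W_F=y^2\mu F^2\Bigl(\frac{\widehat F}{\mu F}\Bigr)'=y^2(F\widehat F'-F'\widehat F)+(2X^2-4eX-4e^2)F\widehat F
$$
is a polynomial. The second expression, and the first together with Lemma~\ref{lem:nabla}(a), give
\begin{equation}\label{eq:wr}
|W_F|_s=\tfrac12s^2|F|_s|\widehat F|_s\quad(s>2^{1/3}),\qquad |W_F|_{\rho'}\gg|F|_{\rho'}|\widehat F|_{\rho'} .
\end{equation}
Suppose that $\deg F\le n$ and $\widehat F=O(X^{-n-1})$. Put $p=X^{-n}F$ and $q=X^{n+1}\widehat F$. Since $|W_F|_s$ is non-decreasing in $s$, \eqref{eq:wr} shows that
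\begin{equation}\label{eq:onezero}
pq\text{ has at most one zero in }2^{1/3}<|X|\le\infty .
\end{equation}

(a) For two roots $e_1,e_2$, choose such polynomials $F_1,F_2$ of least degree, with associated $p_i,q_i$. Suppose that both $p_i$ vanish somewhere in $|e|<|X|\le\infty$. By \eqref{eq:onezero} there is $s>|e|$ such that $|Xp_i|=a_i$ and $|q_i|=b_i$ are constant on $2^{1/3}<|X|\le s$. Say $a_2b_1\ge a_1b_2$. The function
$$
(X-e_1)F_1\widehat{F_2}-(X-e_2)F_2\widehat{F_1}
$$
is a polynomial, because $\widehat{F_i}$ is the transform of $(X-e_i)F_i$ for the common weight $1/y$. Its norm on $|X|\le s$ is at most $a_2b_1/s$. But its value at $e_1$ has absolute value $a_2b_1/|e|$, a contradiction. So some $p_i$ has no zero in $|e|<|X|\le\infty$. For this root $\deg F_i=n$, so $\tau_n\ne0$, and $|p_1|\le|e|$.

(b) We may assume $R\ge1$. The coefficient of $X^{-1}$ in $Y_{22}$ is $-p_1$. Apply \eqref{eq:onezero} to $P$, and to $P^*$ with $n-1$ in place of $n$. The Newton polygons then show that $|Y_{11}|_{2R}=|Y_{22}|_{2R}=1$. Hence $|Y_{12}Y_{21}|_{2R}\le1$, and after conjugating we have $|Y|_{2R}\ll1$. By \eqref{eq:wr}, the product of the norms of the two entries in a row grows by a bounded factor as the radius decreases from $2R$ to $\rho'$. Neither norm decreases, so each grows by a bounded factor.
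\end{proof}

\subsection{The Fuchsian system}

Fix $e=e_1$ and let $e_2,e_3$ be the other roots. Let $\cN$ be the affine variety of systems $\Psi'=A\Psi$ with $A=\sum A_i/(X-e_i)$, where the $A_i$ are $2\times2$ matrices of rank one with traces $-\frac12,\frac12,\frac12$, and
$$
A_1+A_2+A_3=\diag(\nu,\tfrac12-\nu)
$$
for some $\nu$. Let $\cM$ be the affine quotient of $\cN$ by diagonal conjugation. Write $\cN_0$ and $\cM_0$ for the fibres over $\nu=0$.

For $|\nu|\le1$ such a system has a unique formal solution $Y\diag(X^\nu,X^{-\nu}/\mu)$ with $Y=I+O(1/X)$. The recursion for $Y$ divides only by $i$ and $i\pm(2\nu-\frac12)$ with $i\ge1$. So the coefficients of $Y$ are analytic functions of the system.

The matrix $Y$ of the previous subsection arises in this way, with $\nu=n$. Indeed, $Y\diag(X^n,X^{-n}/\mu)$ is a polynomial matrix of determinant $1$ times $\mat1{\widehat1/\mu}0{1/\mu}$. Provided that $\tau_n$ is not identically zero, we obtain a rational map
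$$
\Phi_n:\PP(H^\vee)\dashrightarrow\cM .
$$
By Cramer's rule its coordinates have degree $O(n)$. It is not constant. Indeed, $\Phi_n(\gamma)$ determines $P$, and $P^*$ up to a scalar. These determine the polynomial part $Q$ of $P\widehat1$ through $P^*Q\equiv1\pmod P$, and $Q/P$ determines $\gamma$.

\subsection{A Fredholm determinant}

The following construction is modelled on the tau function of Segal and Wilson \cite{sw}.

Let $\mathcal B$ be the Banach space of sections of the line bundle of Lemma~\ref{lem:space}, in weight $k_0$, on the complement of the open discs $\iota_i(\{|X|<\rho\})$. On the circle $|X|=\rho$, Proposition~\ref{prop:discs}(c) lets us write $\iota_i^*\varphi=X^4U\,(dX)^2$ with $|U-1|_\rho<1$, after scaling $\varphi$. For $f_0\in\mathcal B$ define Laurent series $B_i$ by
$$
\iota_i^*(\varphi^{n/4}f_0)=X^nB_i\,\mu\,(dX)^{k/2}.
$$
They depend on $n$ only through the factor $U^{n/4}$, which tends to $1$ as $|n|\to0$. Moreover $\varphi^{n/4}f_0\in S_k$ if and only if all $X^nB_i$ are holomorphic on $D$.

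Let $Y$ be any matrix of determinant $1$ that is holomorphic on $\rho\le|X|\le\infty$. For each $i$ form the row vector
$$
[(B_i,0)Y^{-1}]_-\,Y .
$$
Let $\Theta_n(Y)f_0$ consist, for all $i$, of its first entry and of the coefficients of $X^{-1},\dots,X^{1-k_0}$ in its second entry.

Fix $\gamma^0$ over $K$ with $\Pi_{k_0}(\gamma^0)\ne0$, and put $Y^0=\mat1{\widehat1}01$ for this functional. For $Y^0$ the first entries are the $[B_i]_-$. When $n=0$ they define a surjection onto the series with negative exponents, by the vanishing of $H^1$. Its kernel is $S_{k_0}$, and there the remaining coordinates give $-\Lambda_{\gamma^0}$. So $\Theta_0(Y^0)$ is invertible, and so is $\Theta_n(Y^0)$ for small $|n|$. We put
$$
g_n(Y)=\det\bigl(\Theta_n(Y)\Theta_n(Y^0)^{-1}\bigr).
$$

To see that this makes sense, let $B^+$ be the holomorphic part of $B$. The row vector equals $([B]_-,0)+[(B^+,0)Y^{-1}]_-Y$. If $Y$ ranges over a set that is bounded on $|X|\ge\rho'$, the second term is bounded on $|X|\ge\rho'$. It is therefore a compact operator whose rows decay geometrically, uniformly in $Y$. So $g_n$ is a Fredholm determinant in the sense of \cite{serre62}. On such a set, $g_n$ is bounded, it is a uniform limit of polynomials in the coefficients of $Y$, and it tends uniformly to $g_0$ as $|n|\to0$.

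\begin{lem}\label{lem:det}
For the matrix $Y$ attached to $(n,\gamma)$ we have $g_n(Y)=c_n\Pi_k(\gamma)/\tau_n(\gamma)^h$, where $c_n\ne0$ is independent of $\gamma$.
\end{lem}

\begin{proof}
Let $F=X^nB\in\OO(D)$ and write $[(B,0)Y^{-1}]_-Y=(X^{-n}F_1,-X^nR)$. Then $(F-F_1,R)$ is an $\OO(D)$-linear combination of $(P,\widehat P)$ and $(P^*,\widehat{P^*})$. It follows that $F_1$ is a polynomial of degree less than $n$ and that $R=\widehat{F-F_1}=O(X^{-n-1})$.

In particular, $\Theta_n(Y)-\Theta_n(Y^0)$ takes values in the finite-dimensional space of tuples whose first entries lie in the span of $X^{-1},\dots,X^{-n}$. The preimage of this space under $\Theta_n(Y^0)$ is $\varphi^{-n/4}S_k$. So up to a constant, $g_n(Y)$ is the determinant of $\Theta_n(Y)$ on $\varphi^{-n/4}S_k$. There $\Theta_n(Y)$ records $F_1$ and the moments of $F-F_1$ of orders $n,\dots,k-2$. The moments of $F$ of orders $0,\dots,k-2$ are obtained from these by a block triangular matrix of determinant $\pm\tau_n$.
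\end{proof}

Conjugating $Y$ by $\diag(\lambda,1)$ multiplies $g_n$ by $\lambda^{(k_0-1)h}$. It divides the lower left entry $\beta$ of $A_1$ by $\lambda$. Hence
$$
G_n=\beta^{(k_0-1)h}g_n(Y)
$$
is a rational function on $\PP(H^\vee)$. By Lemma~\ref{lem:bounds}(b) it is bounded, uniformly in $n$, wherever $\Phi_n$ is bounded. Away from $\tau_n=0$ it vanishes to at least the order of $\Pi_k$.

\section{The limit of the Fuchsian systems}\label{sec:limit}

Analytic spaces are now Berkovich spaces over $K$.

\subsection{Rank one connections}

Let $\cE$ be the curve $y^2=1+4X^3$, with origin $O$. The substitution $y=2Y+1$ gives the smooth model $Y^2+Y=X^3$, whose reduction is supersingular. Let $\zeta$ be the parameter of its formal group. Then
\begin{equation}\label{eq:two}
\min\bigl(v([2]\zeta),\tfrac43\bigr)=4\min\bigl(v(\zeta),\tfrac13\bigr).
\end{equation}

Let $\pi:\cG\to\cE$ be the universal vector extension, which parametrizes line bundles with connection on $\cE$ \cite{mm}. Let $\cG_0$ be the generic fibre of its formal completion. This is a compact connected subgroup. Put $\cG_j=2^j\cG_0$ and $\cG_\infty=\bigcap\cG_j$. Modulo $2$, multiplication by $2$ factors through a proper curve, so $\cG_{j+1}$ lies in the interior of $\cG_j$.

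For $x\in\cG$ let $\delta(x)\ge0$ be least such that the horizontal sections of $x$ converge on $v(\zeta)>\delta(x)$. Connections on $\cE$ are translation invariant, so the same number is obtained on any other residue disc, for instance a generic one.

\begin{lem}\label{lem:G}
\begin{enumerate}[(a)]
\item Multiplication by $2^j$ is an isomorphism $\cG_0\to\cG_j$, and $x\in\cG_j$ if and only if $\delta(x)\le4^{-j}$.
\item Let $x\in\cG_\infty$, and suppose that $\pi(x)$ is a point of type $2$. An analytic function that is not identically zero near $x$ does not vanish at $x$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The non-trivial $2$-torsion points of $\cG$ are given by the forms $\frac12d\log(X-e_i)$. These have Gauss norm $2^{1/3}$, so they are not in $\cG_0$. This gives the first claim.

For $j=0$ the second claim is the usual formula for small radii of convergence: $\delta\le1$ exactly when the connection form has Gauss norm at most $1$. For $a\le1/4$, \eqref{eq:two} shows that $[2]$ is a Galois cover from $v(\zeta)>a$ onto $v(\zeta)>4a$, with group $\cE[2]$. As $[2]^*x'=2x'$, the inequality $\delta(x')\le4a$ implies $\delta(2x')\le a$. Conversely, suppose $\delta(x)\le a$. Each of the four halves of $x$ defines an action of $\cE[2]$ on the line of horizontal sections over $v(\zeta)>a$, and all four characters occur. For the half giving the trivial character the sections descend, so that half has $\delta\le4a$. The claim follows by induction.

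(b) The function cannot vanish on an open subset of the fibre over $\pi(x)$, since such a subset contains Abhyankar points of the surface $\cG$. So if it vanishes at $x$, then $x$ is a rigid point of that fibre. Its completed residue field $F$ is then discretely valued, with residue field finitely generated over $\overline\F_2$. By (a), $\pi(x)$ is divisible by every power of $2$ in $\cE(F)$. By the Lang--N\'eron theorem its reduction lies in $\cE(\overline\F_2)$, so it has odd order $m$. Then $m\pi(x)$ is infinitely $2$-divisible in the formal group over $F$, and hence is zero. A point of type $2$ is not torsion, so this is a contradiction.
\end{proof}

\subsection{Systems with $\nu=0$}

The description below underlies the classical solutions of Picard and Hitchin to the sixth Painlev\'e equation; see \cite{mazzocco}.

Let $Q=(e_1,0)\in\cE$. For $x=(\mathcal L,\nabla)\in\cG$, the direct image of $\mathcal L(O+Q)$ on the $X$-line is a bundle of degree $0$. It has a logarithmic connection with the exponents prescribed for $\cN_0$. The bundle is trivial unless $\mathcal L\cong\OO(O-Q)$. Let $\cG'$ be the complement of this one fibre of $\pi$. We obtain a morphism $\sigma:\cG'\to\cM_0$.

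By a \emph{limit point} we mean a point of $\cM$ that is the limit of a net of points $\Phi_n(\gamma)$ with $n>0$ and $|n|\to0$. The function $p_1$ is eventually bounded along such a net, so Lemma~\ref{lem:bounds}(b) applies.

\begin{lem}\label{lem:sigma}
The variety $\cN_0$ is irreducible, and $\sigma$ identifies $\cG'/\pm1$ with a Zariski open subset of $\cM_0$. The map $\nu:\cM\to\mathbb A^1$ is smooth at $\sigma(x)$ if $2x\ne0$. Every limit point lies in $\sigma(\cG'\cap\cG_\infty)$.
\end{lem}

\begin{proof}
The sum map on three conjugacy classes is a submersion onto matrices of the given trace, except where the $A_i$ commute. On $\cN_0$ this happens only at the finitely many diagonal triples. So $\cN_0$ is a normal threefold. At an irreducible system the torus acts freely with closed orbit, so $\nu$ is smooth at its image in $\cM$.

The matrices $s_i=4A_i-2\tr A_i$ and $s_4=\diag(1,-1)$ are unit vectors in $\mathfrak{sl}_2$ with sum zero. The three vectors $s_i+s_4$ are then mutually orthogonal. Their squared lengths $q_i$ and their determinant $d$ identify $\cM_0$ with the surface $d^2=q_1q_2q_3$, $\sum q_i=4$. This is connected, so $\cN_0$ is irreducible.

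The pull-back of $\sigma(x)$ to $\cE$ is $x\oplus(-x)$, and $\sigma(x)$ is irreducible if $2x\neq0$. So $\sigma$ is injective modulo $\pm1$, and Zariski's main theorem gives the open immersion.

Any system in $\cN_0$ has only apparent singularities on $\cE$. As the fundamental group of $\cE$ is abelian, over an algebraically closed field it acquires a rank one subconnection $x$. If the system is irreducible, it is induced from $x$, and its exponents show that it is $\sigma(x)$. If it is reducible, it has a solution $\prod(X-e_i)^{a_i}$ times a polynomial vector, where $a_i$ is an eigenvalue of $A_i$.

The solutions of the system attached to $(n,\gamma)$ converge on the generic unit disc, since they are built from polynomials, $\mu^{-1}$ and one primitive. The theorem of Dwork and Robba \cite[Chapter~IV]{dgs} says that for such a rank two system the $i$-th Taylor coefficient of the fundamental solution is $O(i)$, with a constant depending only on the Gauss norm of $A$. These bounds pass to the limit. So the solutions of a limit system converge on the generic unit disc too. In the irreducible case this means $x\in\cG_\infty$. In the reducible case it excludes the non-trivial $2$-torsion connections, so $\prod(X-e_i)^{a_i}$ is $1$ or a multiple of $1/\mu$. The exponents at infinity then force the polynomial vector to be constant. The system is triangular and maps to $\sigma(0)$.
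\end{proof}

\begin{lem}\label{lem:limitG}
There is an analytic function $G$ on $\cG_3\cap\cG'$, not identically zero on any open subset, such that $|G_n(\gamma)|\to|G(x)|$ whenever $|n|\to0$ and $\Phi_n(\gamma)\to\sigma(x)$.
\end{lem}

\begin{proof}
Consider a system in $\cN_0$ above $\sigma(\cG_3\cap\cG')$. Its solutions are meromorphic on the disc $v(\zeta)>1/64$ of $\cE$. The local exponents at the $e_i$ show that its matrix $Y$ is holomorphic on the image $|X|>2^{1/32}$ of this disc, and $2^{1/32}<\rho'$. This holds at every Berkovich point, hence uniformly on affinoids, whose Shilov boundaries are finite. So $\beta^{(k_0-1)h}g_0(Y)$ is analytic on this part of $\cN_0$. It is invariant under the torus, and so it defines $G$.

The matrix $Y^0$ comes from a triangular system above $\sigma(0)$, and $g_0(Y^0)=1$. Since $\beta$ is a non-zero function on the irreducible variety $\cN_0$, the function $G$ is not identically zero near $0$. As $\cG_3\cap\cG'$ is smooth and connected, $G$ vanishes on no open subset. The convergence follows from Lemma~\ref{lem:bounds}(b) and the uniform approximation of $g_n$ by polynomials.
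\end{proof}

\section{Counting forms with small ramification}\label{sec:proof}

By Lemma~\ref{lem:bounds}(a) it is enough to count, for each of the three roots $e$, the forms $f\in\cF_k$ with $\tau_n(\gamma_f)\ne0$ and $|p_1|\le2$. We fix $e$ and call these forms \emph{admissible}. We assume that $2^r\mid n$.

Let $Z\subset\cG_\infty\cap\cG'$ be the set of $x$ such that $\sigma(x)$ is a limit of points $\Phi_n(\gamma_f)$, with $f$ admissible and $|n|\to0$. It is compact, and $G$ vanishes on it. By Lemma~\ref{lem:G}(b), $\pi(Z)$ misses the Gauss point of $\cE$. So it lies in finitely many residue discs. Fix an odd integer $m$ that kills the corresponding points of $\cE(\overline\F_2)$.

For $x\in\cG_j$ put
$$
z_j(x)=1/X\bigl(m\,\pi(2^{-j}x)\bigr),
$$
where $2^{-j}x\in\cG_0$. This function is even in $x$. The condition $v(z_j)>0$ does not depend on $j$, and it holds on $Z$. Where it holds, \eqref{eq:two} gives
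\begin{equation}\label{eq:z}
\min\bigl(v(z_j),\tfrac83\bigr)=4\min\bigl(v(z_{j+1}),\tfrac23\bigr).
\end{equation}
The compact sets $\cV_j=\{x\in\cG_\infty:v(z_j(x))\ge1/4\}$ satisfy $\cV_j=2^j\cV_0$. They shrink to the finite set $\cG[m]\subset\cG'$. Fix $j_0\ge1$ with $\cV_{j_0}\subset\cG'$.

\subsection{Test functions}

Let $j\ge j_0$ and let $a\ge1/4$ be rational. Near $\sigma(\cV_j)$ the function $z_j$ is analytic on $\cM_0$, and it extends locally to $\cM$. Choose finitely many such extensions, on affinoid neighbourhoods covering $\sigma(\cV_j)$. On overlaps they differ by $O(|\nu|)$. Every limit point outside $\sigma(\cV_j)$ has $v(z_j)<1/4$. So for $r$ large in terms of $j$ and $a$, compactness shows that
$$
\phi_{j,a}=\min\bigl(a,\max(\tfrac14,v(z_j\circ\Phi_n))\bigr),
$$
extended by the constant $1/4$, is a well-defined continuous piecewise linear function on the Berkovich line $\PP(H^\vee)$.

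We use potential theory on this line over $\C_2$, as in \cite{br}. Let $\lambda_{j,a}$ be the pull-back under $z_j\circ\Phi_n$ of the unit mass at the Gauss point of radius $2^{-a}$. It is a positive measure, and the Laplacian of $\phi_{j,a}$ is $\lambda_{j,a}-\lambda_{j,1/4}$. A Laplacian has total mass zero. So the mass $d_j$ of $\lambda_{j,a}$ does not depend on $a$.

\begin{lem}\label{lem:degree}
There is $C_1$ such that $d_j\le C_14^{-j}n$ for all $j\ge j_0$ and all $r$ that are large in terms of $j$.
\end{lem}

\begin{proof}
By \eqref{eq:z}, for large $r$ we have $\phi_{j,2}-\phi_{j,1}=4(\phi_{j+1,1/2}-\phi_{j+1,1/4})$. Taking Laplacians gives $d_j=4d_{j+1}$.

Near $\cG[m]$, the function $z_0$ is a power series in $z_{j_0}$ with a simple zero at $0$. It extends to a fixed rational function on $\cM$ that is regular at $\sigma(\cG[m])$. For a fixed large $a$, the measure $\lambda_{j_0,a}$ is therefore bounded by the pull-back of a unit point mass under $z_0\circ\Phi_n$. This map has degree $O(n)$, so $d_{j_0}\ll n$.
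\end{proof}

\begin{prop}\label{prop:few}
There is $C_2$ such that, for all large $j$ and all $r$ that are large in terms of $j$, at most $C_2\,j\,4^{-j}n$ admissible forms have $\phi_{j,2}(\gamma_f)=2$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the compact set of $x\in\cV_0$ for which $z_0(x)$ is the Gauss point of radius $1/4$. For $x\in\Sigma$ and large $j$ we have $2^jx=x_0+\exp(2^j\log x)$ with $x_0\in\cG[m]$. Let $G^{x_0}$ be the lowest non-zero homogeneous part of $G(x_0+\exp(\cdot))$. By Lemma~\ref{lem:G}(b), $G^{x_0}\circ\log$ has no zero on $\Sigma$, so its absolute value is bounded below there. Hence $v(G)\le C_3j$ on $2^j\Sigma$ for large $j$, with $C_3$ independent of $j$.

As $r\to\infty$, the images under $\Phi_n$ of the supports of $\lambda_{j,2}$ accumulate only on $\sigma(2^j\Sigma)$. By Lemma~\ref{lem:limitG}, for large $r$ we have $v(G_n)\le C_3j+1$ on the support of $\lambda_{j,2}$. On the set where $\phi_{j,1}=1$, the map $\Phi_n$ stays in a fixed compact set. So there $v(G_n)\ge-C_4$, with $C_4$ independent of $j$.

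Put $\phi=\phi_{j,2}-\phi_{j,1}$. It takes values in $[0,1]$, and it is not identically $1$ because $\Phi_n$ has a pole. If $\phi=0$ there is nothing to prove. Otherwise $\lambda_{j,2}\ne0$, so $G_n$ is not identically zero. It has no pole where $\phi>0$. By Proposition~\ref{prop:periods} and Lemma~\ref{lem:det}, the number to be bounded is at most the sum of $\phi$ over the divisor of $G_n$. By the Poincar\'e--Lelong formula and the symmetry of the Laplacian, this sum equals
$$
\int v(G_n)\,d\lambda_{j,2}-\int v(G_n)\,d\lambda_{j,1}\le(C_3j+1+C_4)\,d_j .
$$
Now apply Lemma~\ref{lem:degree}.
\end{proof}

\subsection{Ramification}

\begin{prop}\label{prop:ram}
For each $j\ge j_0$ there is $c_j>0$ such that, for large $r$, every admissible $f$ with $e(f)\le c_j2^r$ has $\phi_{j,2}(\gamma_f)=2$.
\end{prop}

\begin{proof}
In this proof constants may depend on $j$. For large $r$, the point $\Phi_n(\gamma_f)$ lies in any prescribed neighbourhood of the compact set $\sigma(Z)$. So we may work near a single point $\sigma(x_0)$ with $x_0\in Z$. If $x_0=0$, then $z_j(x_0)=0$ and the conclusion holds on a neighbourhood.

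Otherwise $2x_0\ne0$, by Lemma~\ref{lem:G}(a), and $\nu$ is smooth at $\sigma(x_0)$. Choose a section of $\cN\to\cM$ on a small affinoid neighbourhood. The point $\Phi_n(\gamma_f)$ is rational over $KK_f$ and has $|\nu|\le2^{-r}$. By Hensel's lemma it lies within $O(2^{-r})$ of a $KK_f$-rational point $\sigma(x)$ of $\cM_0$. Here $x$ is rational over a field $F$ with $[F:K]\le2e(f)$. If the neighbourhood is small, then $v(z_0(x))>0$.

On $\cE$, a gauge transformation with rational coefficients puts $\sigma(x)$ in the form $\diag(\eta_1,\eta_2)$, where the $\eta_i$ are connection forms for $\pm x$. By compactness, the transformation and its inverse have bounded Gauss norm. Apply it to the system $\Phi_n(\gamma_f)$. The polynomial solution $(P,P^*)$ becomes a non-zero pair $\psi=(\psi_1,\psi_2)$ of rational functions on $\cE$ with
$$
d\psi=\bigl(\diag(\eta_1,\eta_2)+O(2^{-r})\bigr)\psi
$$
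in the Gauss norm. Taking the component of larger norm, we get $\eta_i=d\log\psi_i+\omega$ with $|\omega|\ll2^{-r}$.

On a generic residue disc $\psi_i$ is a unit, and $\int\omega=\sum b_l\zeta^l/l$ with $v(b_l)\ge r-O(1)$. We have $l\,v(\zeta)-v(l)\ge\log_2v(\zeta)$ for all $l\ge1$. So $\exp\int\omega$ converges for $v(\zeta)>C2^{-r}$, for some constant $C$. Thus $\delta(x)\le C2^{-r}$.

By Lemma~\ref{lem:G}(a), $x\in\cG_J$ for some $J\ge j$ with $4^J\gg2^r$, and $z_J(x)\in F$. The valuation of $z_J(x)$ is positive, so it is $\gg1/e(f)$. By \eqref{eq:z},
$$
v(z_j(x))\ge\min\bigl(\tfrac83,\,4^{J-j}v(z_J(x))\bigr).
$$
This is at least $2$ when $e(f)/2^r$ is small enough. The same then holds at $\Phi_n(\gamma_f)$, which is within $O(2^{-r})$ of $\sigma(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $j$ so large that $C_2\,j\,4^{-j}\le\varepsilon/3$ for each of the three roots $e$. Propositions~\ref{prop:few} and~\ref{prop:ram} give the theorem for all $r$ beyond some $r_0$, with $c$ the least of the three constants $c_j$. After decreasing $c$ so that $c\,2^{r_0}<1$, the set to be counted is empty for the remaining $r$.
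\end{proof}

\section{On the range of weights}\label{sec:remarks}

Corollary~\ref{cor:main}(a) extends from integers to generic $2$-adic weights.

\begin{cor}
There is a dense $G_\delta$ subset of $2\Z_2$ such that, for each $\kappa$ in it and each $d$, the proportion of $f\in\cF_k$ with $[K_f:\Q]\le d$ tends to $0$ along every sequence of weights $k\to\infty$ that converges $2$-adically to $\kappa$.
\end{cor}

\begin{proof}
For each $d$, every even $k_0\ge18$ has an open neighbourhood in $2\Z_2$ on which the proportion is at most $1/d$ for all large $k$. The union of these neighbourhoods is open and dense. Intersect these unions over all $d$.
\end{proof}

Our constants come from compactness arguments, and we have no control over their dependence on $k_0$. For this reason we obtain neither density zero along all weights nor a bound for the total number of Galois orbits. The condition $k_0\ge18$ enters only through the count of zeros in Proposition~\ref{prop:periods}. The condition that $8$ exactly divides $N$ is essential to the method, since it produces the supersingular curve $\cE$. In particular we prove nothing about level one.

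\end{document}
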